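\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb}

\newtheorem{theor}{Theorem}[section]
\newtheorem{propo}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{Simplicial arrangements of rank at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cuntz and M\"ucksch proved that irreducible supersolvable simplicial arrangements of rank at least four are crystallographic. We show that from rank five on the hypothesis of supersolvability can be omitted. This classifies all irreducible real simplicial arrangements of rank $\ell\geq5$: there are $\ell+2$ classical ones in each rank, and thirteen exceptions in total. The bound five is optimal. In rank four we prove that an intersection of codimension two lies in at most eight hyperplanes.
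\end{abstract}

\maketitle

\section{Introduction}

A finite real arrangement of linear hyperplanes is called simplicial if all its chambers are simplicial cones. The study of these arrangements began with Melchior \cite{Mel}. Catalogues were compiled by Gr\"unbaum \cite{Gru} in rank three and by Gr\"unbaum and Shephard \cite{GS} in rank four, see also \cite{Geis}. The first catalogue is still growing \cite{Cun12,Sil}.

Two subclasses have been classified in all ranks. Cuntz and Heckenberger determined the crystallographic arrangements \cite{Cun11,CH}. Cuntz and M\"ucksch determined the supersolvable simplicial arrangements \cite[Thm.~1.2]{CM}: an irreducible one of rank $\ell\geq4$ is crystallographic, and is therefore $\Ac(A_\ell)$, $\Ac_\ell^{\ell-1}$ or $\Ac_\ell^\ell$. Here
\[
\Ac_\ell^k=\{\ker(x_i\pm x_j)\mid i<j\}\cup\{\ker x_i\mid i\leq k\}.
\]
Our main theorem says that for $\ell\geq5$ this integrality follows from simpliciality alone. We write $(W,T)$ for the restriction of $\Ac(W)$ to the fixed space of a parabolic subgroup of type $T$.

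\begin{theor}\label{main}
Every irreducible simplicial $\ell$-arrangement with $\ell\geq5$ is crystallographic. It is linearly isomorphic to $\Ac(A_\ell)$, to some $\Ac_\ell^k$ with $0\leq k\leq\ell$, or to one of the following:
\[
\begin{array}{ll}
\ell=5:&(E_6,A_1),\ (E_7,A_2),\ (E_7,A_1^2),\ (E_8,A_3),\ (E_8,A_1A_2),\ (E_8,A_1^3),\\
\ell=6:&\Ac(E_6),\ (E_7,A_1),\ (E_8,A_2),\ (E_8,A_1^2),\\
\ell=7:&\Ac(E_7),\ (E_8,A_1),\\
\ell=8:&\Ac(E_8).
\end{array}
\]
\end{theor}

In particular all these arrangements are defined over $\mathbb Q$, and they are inductively free by \cite{BC}. The range of $\ell$ is optimal, since $\Ac(H_4)$ is not crystallographic.

We do not obtain a classification in rank four. There we prove the following counterpart of \cite[Prop.~5.1]{CM}, without supersolvability.

\begin{theor}\label{four}
If $\Ac$ is an irreducible simplicial $4$-arrangement, then $|\Ac_X|\leq8$ for all $X\in L_2(\Ac)$.
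\end{theor}

The largest value among the known examples is $6$; we do not know whether $7$ or $8$ occurs.

From \cite{CM} we take the Coxeter graphs, the use of a theorem of Sylvester--Gallai type, and the plan of bounding the localizations before proving integrality. Planar sets of roots like those of Section~\ref{sec:cryst} are a familiar tool for crystallographic arrangements, cf.\ \cite{Cun21}. We cite two computer-assisted results: the enumeration \cite{Cun12}, needed only up to $13$ lines, and the classification \cite{CH}, needed only to pass from ``crystallographic'' to the list.

Section~\ref{sec:prel} collects known facts, and Section~\ref{sec:poly} attaches polytopes to localizations. Section~\ref{sec:three} finds a vertex of a special shape on every line of a simplicial $3$-arrangement. Section~\ref{sec:four} treats rank four. In Section~\ref{sec:five} we show that only seven irreducible localizations of rank three can occur in rank at least five. In Section~\ref{sec:cryst} we glue their root systems together.

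\section{Recollection and preliminaries}\label{sec:prel}

\subsection{Simplicial arrangements}
All arrangements are real, finite and central. As in \cite{OT}, $L_q(\Ac)$ is the set of intersections of codimension $q$, $\Ac_X$ is the localization and $\Ac^X$ is the restriction. Localizations are regarded as essential arrangements.

The \emph{Coxeter graph} $\Gamma(K)$ of a chamber $K$ has the walls of $K$ as vertices, with an edge between $H$ and $H'$ if $|\Ac_{H\cap H'}|\geq3$.

\begin{propo}[{\cite[Lemmas 2.17, 3.5, 3.7, 3.11]{CM}}]\label{basic}
Let $\Ac$ be simplicial. Its localizations and restrictions are simplicial, and the Coxeter graphs of localizations are the corresponding induced subgraphs. The arrangement $\Ac$ is irreducible if and only if one, equivalently every, $\Gamma(K)$ is connected. In that case all restrictions of $\Ac$ are irreducible.
\end{propo}

Thus the components of $\Gamma(K)$ correspond to the irreducible factors. If $\Ac$ is irreducible of rank $\ell$, each irreducible localization of rank $r<\ell$ is contained in one of rank $r+1$.

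We view $3$-arrangements as line arrangements in the projective plane. In an irreducible simplicial one, \emph{no two double points are adjacent}, since otherwise some Coxeter graph would be disconnected. Every line has at least three vertices, so at least two of them are not double.

A simplicial arrangement is \emph{crystallographic} if one can choose defining forms $\pm\alpha_H$ such that, for every chamber, all $\alpha_H$ are integral combinations of the forms of its walls.

\begin{theor}[{\cite{Cun11,CH}, see \cite[Thm.~2.13]{CM}}]\label{CHthm}
The irreducible crystallographic arrangements of rank at least four are the restrictions of irreducible Weyl arrangements of that dimension.
\end{theor}

\subsection{Small arrangements of rank three}
Let $e_1,e_2,e_3$ be the coordinate forms on $\RR^3$ and $v^\pm=e_1+e_2\pm e_3$. Consider the following sets of forms, taken up to sign:
\begin{gather*}
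\Phi_{6+k}=\{e_i\pm e_j\}\cup\{2e_i\mid i\leq k\}\quad(k=0,1,2),\\
C_3=\{e_i\pm e_j,\,2e_i\},\qquad B_3=\{e_i\pm e_j,\,e_i\},\\
\Phi_{10}=B_3\cup\{v^+\},\qquad \Phi_{11}=B_3\cup\{v^+,v^-\},\qquad \Phi_{10}'=\Phi_{11}\setminus\{e_1-e_2\}.
\end{gather*}
These eight sets define seven arrangements, which we call \emph{small}. We also need
\[
\Psi_{12}=B_3\cup\{-e_1+e_2+e_3,\ e_1-e_2+e_3,\ e_1+e_2-e_3\},\qquad \Psi_{13}=\Psi_{12}\cup\{v^+\}.
\]

\begin{theor}[\cite{Gru,Cun12}]\label{list}
An irreducible simplicial arrangement of at most $13$ lines, with no point on more than four of them, is small or is given by $\Psi_{12}$ or $\Psi_{13}$, up to linear isomorphism.
\end{theor}

Indeed, by \cite{Cun12} Gr\"unbaum's catalogue is complete in this range. It has fourteen irreducible entries. Five of them, namely $\Ac(10,1)$, $\Ac(12,1)$, $\Ac(12,2)$, $\Ac(13,1)$ and $\Ac(13,3)$, have a point on at least five lines. The other nine are those above. Each arises from $\Ac(A_3)$ by repeatedly joining two existing vertices, so its realization is unique.

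\section{Polytopes for simplicial arrangements}\label{sec:poly}

Let $\Ac$ be simplicial in $V$, let $X$ be an intersection and let $Z\in\Ac^X$.

\begin{defin}
Fix $u\in X\setminus Z$, and put
\[
S(X,Z)=\{\beta\in V^*\mid \ker\beta\in\Ac_Z\setminus\Ac_X,\ \beta(u)=1\},\qquad P(X,Z)=\operatorname{conv}S(X,Z).
\]
A different choice of $u$ multiplies these sets by a scalar.
\end{defin}

Let $C$ be a chamber of $\Ac_X$. The points of $C$ at which all $\beta\in S(X,Z)$ are positive form a chamber $K_C$ of $\Ac_Z$. Since $K_C$ is simplicial, its walls are those of $C$ and exactly one more, say $\ker\beta_C$. Every difference $\beta-\beta_C$ is a nonnegative combination of the inward forms of the walls of $C$. So $\beta_C$ is the vertex of $P(X,Z)$ minimized by the vectors of $C$, and every vertex arises in this way.

The \emph{cell} of a vertex $\beta$ is the set of chambers $C$ with $\beta_C=\beta$. They fill the normal cone of $\beta$. A wall $H$ of $C$ is \emph{marked} if the chamber across $H$ lies in another cell. This happens exactly when some $\beta_C+t\alpha_H$ with $t\neq0$ belongs to $S(X,Z)$, that is, when $H$ and $\ker\beta_C$ form an edge of $\Gamma(K_C)$.

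\begin{lemma}\label{cells}
Suppose that $\Ac_Z$ is irreducible.
\begin{enumerate}
\item If $X$ has rank two and $|\Ac_X|=m\geq3$, then $P(X,Z)$ is a polygon with at least $m$ vertices.
\item If $X$ has rank three, then each cell either has at most two chambers or is a \emph{star}, that is, the set of all chambers around a vertex of $\Ac_X$ on the sphere. In a star, the marked walls are those opposite to the centre.
\end{enumerate}
\end{lemma}
\begin{proof}
Every chamber has a marked wall, because $\Gamma(K_C)$ is connected. In (1), a cell therefore contains at most two of the $2m$ chambers.

In (2), a cell with more than two chambers contains a chamber $C$ with two unmarked walls. The localization at these two walls and $\ker\beta_C$ has $\{\ker\beta_C\}$ as a factor. So $\beta_C$ is constant around their common vertex, and the third wall of each chamber around it is marked.
\end{proof}

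Now let $Z\subset Y\subset X$ be intersections of dimensions $1,2,3$, and let $p\in X\setminus Y$. View $\Ac^X$ with $Y$ as the line at infinity. The other lines through $Z$ form a parallel class $Y_1,\dots,Y_s$, in its natural order. The line induced by $\beta\in S(Y,Z)$ is determined by $\beta(p)$. Hence the level sets of $p$ on $S(Y,Z)$ are, in order and up to scalars, the sets $S(X,Y_1),\dots,S(X,Y_s)$. We call them the \emph{levels}.

Suppose in addition that $\Ac_X$ consists of one or two hyperplanes. For a line $M\in\Ac^X$, the polytope $P(X,M)$ is a point, a segment or a parallelogram. Its \emph{type} $\tau(M)$ is the set of $H\in\Ac_X$ such that it has an edge parallel to $\alpha_H$. Thus it has $2^{|\tau(M)|}$ vertices.

\begin{lemma}\label{types}
Two lines of $\Ac^X$ meeting in a double point have disjoint types. If three lines meet in a triple point and one has empty type, then the other two have equal types.
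\end{lemma}
\begin{proof}
Let $M,M'$ be consecutive lines at a vertex $q$. Some chamber of $\Ac_q$ has as its walls the members of $\Ac_X$ and two hyperplanes $H,H'$ inducing $M,M'$. In its Coxeter graph, the neighbours of $H$ and $H'$ in $\Ac_X$ are $\tau(M)$ and $\tau(M')$.

By Proposition~\ref{basic}, $q$ is double if and only if $H$ and $H'$ lie in different components. This gives the first claim. If $q$ is not double, then $\tau(M)\cup\tau(M')$ is the part of $\Ac_X$ in the irreducible factor containing $\Ac_q\setminus\Ac_X$. This set does not depend on the pair $M,M'$, which gives the second claim.
\end{proof}

\section{The rank $3$ case}\label{sec:three}

The next proof resembles the search for an ear in a triangulated polygon.

\begin{propo}\label{ear}
In an irreducible simplicial $3$-arrangement, take any line as the line at infinity. There is a parallel class $Y_1,\dots,Y_s$ with $2\leq s\leq5$ and the following property. If $s\geq4$, then after possibly reversing the order:
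\begin{itemize}
\item[$(*)$] there are lines $G,M$ such that $G$ is parallel to no other line, $Y_1,G,M$ meet in a triple point, and $Y_2,M$ meet in a double point.
\end{itemize}
If $s=5$, then $(*)$ holds for both orders.
\end{propo}
\begin{proof}
We identify directions with angles. Call a direction \emph{wide} if at least two lines are parallel to it. There are at least two wide parallel classes.

Between consecutive lines with a wide direction $u$ there is a chamber unbounded in direction $u$. It is a half-strip closed off by a single segment, its \emph{base}. We say that $u$ \emph{sees} the lines containing these bases. Call such a line $M$ \emph{bad} for $u$ if both open arcs from $u$ to the two directions of $M$ contain a wide direction.

We claim that some wide direction sees no bad line. Suppose not. Among all $u$, all bad $M$ and both arcs, choose an arc with the fewest wide directions. We may write it as $(u,m)$ with $u<m<u+\pi$. Choose a wide $u'\in(u,m)$ and a bad line $M'$ for $u'$, with direction $m'\in(u',u'+\pi)$. By minimality, neither $(u',m')$ nor $(m'-\pi,u')$ is contained in $(u,m)$. Hence
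\[
u<u'<m<m'<u+\pi.
\]
Let $p\in M$ and $p'\in M'$ be interior points of the two bases, and let $d$ be the direction of $p'-p$. A half-strip lies on that side of any non-parallel line towards which it is directed. Applied to the lines with directions $u$ and $u'$, this gives $d\in(u',u+\pi)$. Applied to $M$, it gives $d\in[m-\pi,m]$, so $d\in(u',m]$. Applied to $M'$, it gives $d\in[m',m'+\pi]$. This contradiction proves the claim.

Let the direction just found point upwards, with lines $Y_1,\dots,Y_s$ from left to right. The upper envelope of the non-vertical lines is a convex polygonal curve whose breaks lie on the $Y_i$. Its point $q_i$ on $Y_i$ is double exactly when there is no break at $q_i$. So each segment of the envelope crosses at most two of the $s-1$ strips.

Let $\sigma^-$ and $\sigma^+$ be the least and greatest slopes of non-vertical wide classes. Since double points at infinity are not adjacent, there is at most one line $G$ of slope less than $\sigma^-$. If $G$ exists, the envelope begins along $G$. It breaks at $q_1$, because $q_1$ is adjacent to the double point of $G$ at infinity. The same applies at the right end.

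As no bad line is seen, the envelope has only the slopes $\sigma^-$ and $\sigma^+$ between $Y_1$ and $Y_s$. Hence $s\leq5$.

If $s\geq4$, both slopes occur and one of the two segments crosses two strips; if $s=5$, both do. Suppose that the left one does, and let $M$ be its line. Then $q_2$ is double, so $q_1$ is not. The only further line that can pass through $q_1$ is $G$. This is $(*)$.
\end{proof}

\begin{corol}\label{levels}
Let $\Ac$ be irreducible and simplicial of rank $\ell\in\{4,5\}$. Let $Y\subset X$ be intersections of dimensions $2$ and $3$, with $\Ac_Y$ irreducible and $|\Ac_X|=\ell-3$. Then there is $Z\in\Ac^Y$ such that $\Ac_Z$ is irreducible and $S(Y,Z)$ has $s\leq5$ levels. Their types $\tau_i=\tau(Y_i)$ can be ordered so that
\[
\tau_1\cap\tau_2=\emptyset\ \text{ if } s\geq4,\qquad \tau_4\cap\tau_5=\emptyset\ \text{ if } s=5.
\]
\end{corol}
\begin{proof}
Apply Proposition~\ref{ear} to $\Ac^X$ with $Y$ at infinity, and let $Z$ be the common point of the $Y_i$. Since $\Ac_Y$ is irreducible and $|\Ac_Z\setminus\Ac_Y|\geq2$, also $\Ac_Z$ is irreducible. We have $\tau(Y)=\Ac_X$. In the situation $(*)$, Lemma~\ref{types} gives in turn $\tau(G)=\emptyset$, $\tau(M)=\tau_1$ and $\tau_1\cap\tau_2=\emptyset$.
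\end{proof}

\section{The rank $4$ case}\label{sec:four}

\begin{proof}[Proof of Theorem~\ref{four}]
Let $Y\in L_2(\Ac)$ with $|\Ac_Y|\geq3$, and apply Corollary~\ref{levels} with any $X\in\Ac_Y$. Each level contains at most two vertices of $P(Y,Z)$, and two levels of disjoint types contain at most three together. So $P(Y,Z)$ has at most $3+2+3$ vertices. Now use Lemma~\ref{cells}(1).
\end{proof}

Let $X$ have rank two with $|\Ac_X|\geq3$. Call $Y\in\Ac^X$ \emph{thick} if $\Ac_Y$ is irreducible, and \emph{thin} otherwise. In the thin case $|\Ac_Y\setminus\Ac_X|=1$.

\begin{lemma}\label{twothick}
Let $\Ac$ be an irreducible simplicial $4$-arrangement. If exactly two members of $\Ac^X$ are thick, then $|\Ac_X|\leq4$.
\end{lemma}
\begin{proof}
Let $H\in\Ac_X$, and view $\Ac^H$ with $X$ at infinity. The thick members give two parallel classes, $\xi=\xi_1,\dots,\xi_a$ and $\eta=\eta_1,\dots,\eta_b$, listed increasingly, with $a,b\geq2$. The thin members give double points at infinity, so each further line is alone in its class.

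Consider such a line, say of positive slope. The two triangles along its upper end have a common finite vertex, which lies on $\xi=\xi_a$ and on $\eta=\eta_b$. Likewise the line passes through $(\xi_1,\eta_1)$. Thus all further lines are diagonals of the rectangle bounded by the outermost lines.

The vertices in the interior of a side of this rectangle are double, so $a,b\leq3$. Suppose that $a=3$. The points $(\xi_2,\eta_1)$ and $(\xi_2,\eta_b)$ are double. Hence no corner is double, and both diagonals are present. If the line $\xi=\xi_2$ missed the centre, it would have at least two vertices between those two points, at most one of them not double. This would give adjacent double points. So $\xi_2=(\xi_1+\xi_3)/2$.

Let $Y$ be thick. We have shown that, for every $H\in\Ac_X$, the set $S(X,Y)$ lies on at most three lines parallel to $\alpha_H$, equally spaced if there are three. Suppose that $|\Ac_X|\geq5$. By Lemma~\ref{cells}(1), $P(X,Y)$ is a pentagon or a hexagon. A hexagon would have two edges in each of five directions, which is impossible.

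A pentagon $ABCDE$ would have exactly one edge in each of five directions. The vertex opposite to an edge would be twice as far from its line as the two remaining vertices. So the triangles on three consecutive vertices have a common area, say $1$, and the other five triangles have area $2$. The Pl\"ucker relation
\[
[ABD][ACE]=[ABC][ADE]+[ABE][ACD]
\]
then reads $4=3$.
\end{proof}

\section{The rank $\geq5$ case}\label{sec:five}

In this section $\Ac$ is irreducible and simplicial of rank at least five. Every irreducible localization of rank two or three lies in one of rank five, so in the proofs we assume that $\Ac$ has rank five.

\begin{propo}\label{mult}
We have $|\Ac_X|\leq4$ for all $X\in L_2(\Ac)$.
\end{propo}
\begin{proof}
Let $|\Ac_X|\geq3$. The $3$-arrangement $\Ac^X$ has a thick line. If two thin lines are consecutive at a vertex $Z$, then the Coxeter graph of a corresponding chamber shows that $\Ac_X$ is a factor of $\Ac_Z$. In that case all lines through $Z$ are thin.

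It follows that every non-double vertex of a thick line lies on a second thick line. Each line has at least two such vertices, so the thick lines are not concurrent. By the Sylvester--Gallai theorem, some vertex $Z$ lies on exactly two thick lines. Then $\Ac_Z$ is irreducible, and Lemma~\ref{twothick} applies to it.
\end{proof}

\begin{theor}\label{small}
Every irreducible localization $\Ac_Y$ of rank three is small.
\end{theor}
\begin{proof}
Let $n=|\Ac_Y|$, let $N$ be the number of chambers of $\Ac_Y$, and let $t_k$ be its number of $k$-fold points. Proposition~\ref{mult} and Euler's formula give
\begin{equation}\label{euler}
t_2=3+t_4,\qquad N=4(2+t_3+2t_4),\qquad \binom n2=3+3t_3+7t_4 .
\end{equation}
Choose a double point $X$ of $\Ac_Y$ and $p\in X\setminus Y$. Take $Z$ from Corollary~\ref{levels} and put $P=P(Y,Z)$. The \emph{size} of a level is the total number of chambers in the cells of the vertices of $P$ on it. The sizes add up to $N$.

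By Lemma~\ref{cells}(2), a cell has at most $8$ chambers, so a level has size at most $32$. The cells of an outer level are those containing the four chambers at $p$, or those at $-p$. There are three cases.
\begin{itemize}
\item There is one such cell. It is the star of $\pm p$, and the size is $4$.
\item There are two, and the size is at most $16$.
\item There are four. Each has a chamber with two marked walls, so none is a star, and the size is at most $8$.
\end{itemize}
If $\tau_1\cap\tau_2=\emptyset$, levels $1$ and $2$ together have size at most $4+32$, $16+16$ or $8+8$, respectively. Hence $N\leq36+32+36=104$. By \eqref{euler} we get $t_3+2t_4\leq24$ and $\binom n2\leq87$, so $n\leq13$. By Theorem~\ref{list} it remains to exclude $\Psi_{12}$ and $\Psi_{13}$, for which $N=84$ and $N=96$.

We describe their chambers. Up to signed permutations, the chambers of $B_3$ have vertices $(0,0,1)$, $(1,0,1)$, $(1,1,1)$. In $\Psi_{13}$ each of them is cut in two by the segment from $(1,0,1)$ to the double point $(1,1,2)$. In $\Psi_{12}$ the twelve cuts along $v^+$ are missing.

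The fourfold vertices of $\Psi_{12}$ form the hexagon
\[
(1,0,0),\ (1,1,0),\ (0,1,0),\ (0,1,1),\ (0,0,1),\ (1,0,1)
\]
and its negative. So for $\Psi_{12}$ at most six cells have $8$ chambers, and all others have at most $6$.

Now make the choice $p=(1,1,2)$. Suppose that $\tau_1=\emptyset$. A vertex of $P$ on level $2$ is adjacent to the vertex on level $1$. So its cell contains a chamber across one of the four sides of the star of $\pm p$. Up to sign, the far vertices of these four chambers are $(2,1,1)$, $(1,2,1)$, $(1,-1,2)$ and $(-1,1,2)$, and all are double. By Lemma~\ref{cells}(2), each such cell has at most $4$ chambers.

Therefore, whenever $\tau_1\cap\tau_2=\emptyset$, levels $1$ and $2$ either have total size at most $20$, or consist of at most four cells. If $s\leq4$, this gives $N\leq32+32+16=80$, which is too small. So $s=5$, and the same alternative holds at both ends. If size at most $20$ occurs at one or both ends, then $N\leq20+64<96$ for $\Psi_{13}$, and $N\leq20+60<84$ for $\Psi_{12}$.

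Thus there are at most twelve cells. To reach $N=96$, respectively $N=84$, there must be exactly twelve, all of them stars of non-double vertices.

Call the twelve signed permutations of $(1,0,1)$ \emph{midpoints}. Every chamber has exactly one midpoint among its vertices. Each point $(\pm1,\pm1,\pm1)$ lies in a chamber whose other vertices are a midpoint and a double point. If no cell were centred at a midpoint, these eight triple points would all be centres, and $N\leq8\cdot6+4\cdot8=80$. So some midpoint is a centre.

A chamber across a side of its star has that side marked, and the opposite vertex is a midpoint. By Lemma~\ref{cells}(2), this midpoint is a centre too. Hence all twelve midpoints are centres, and $P$ has the normal fan of the cuboctahedron. The triangular and rectangular faces force all edges to have equal length, so $P$ is a cuboctahedron. Up to a homothety, $p$ takes the seven values $0,\pm1,\pm2,\pm3$ on its vertices. This contradicts $s\leq5$.
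\end{proof}

\section{The crystallographic property}\label{sec:cryst}

\begin{theor}\label{glue}
Let $\Ac$ be an irreducible simplicial arrangement of rank at least three. If all its irreducible localizations of rank three are small, then $\Ac$ is crystallographic.
\end{theor}

We assume these hypotheses until the theorem is proved. The difficulty is that a localization of type $B_2$ carries two root systems, and these have to be chosen compatibly.

\subsection{Weights}
A \emph{pencil} is a localization of rank two with at least three hyperplanes. Two distinct hyperplanes are \emph{joined} if they lie in a common pencil; otherwise we write $a\perp b$. Joined hyperplanes are \emph{neighbours} unless they are \emph{opposite} in the cyclic order of a $4$-pencil.

A choice of defining forms is \emph{standard} on a pencil if, up to signs, they are $\alpha,\beta,\alpha+\beta$ or $\alpha,\beta,\alpha\pm\beta$. In the second case $\alpha,\beta$ are \emph{short} and $\alpha\pm\beta$ are \emph{long} in this pencil. A \emph{model} of an irreducible localization of rank three is a choice of forms identifying it with one of the eight sets of Section~\ref{sec:prel}. These forms are its \emph{roots}, and they are standard on every pencil.

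Choose forms $\alpha_a$ for all $a\in\Ac$. For joined $a,b$ put
\[
w(a,b)=-\log_2\min\{|t|\mid t\neq0,\ \ker(\alpha_a+t\alpha_b)\in\Ac\}.
\]
For standard forms, $w(a,b)=1$ if $a$ is short and $b$ is long in their pencil, and $w(a,b)=0$ otherwise. Replacing each $\alpha_a$ by $2^{-\varphi(a)}\alpha_a$ adds $\varphi(a)-\varphi(b)$ to $w(a,b)$. It follows that the forms are standard on a pencil as soon as all its weights are nonnegative integers.

A \emph{walk} is a sequence in which consecutive hyperplanes are joined. Its weight is $w(a_0,\dots,a_r)=\sum w(a_{i-1},a_i)$. Weights of closed walks, and comparisons of walks with the same ends, do not depend on the forms. So they can be computed in models. In particular:
\begin{itemize}
\item $w(a,b,a)$ is $1$ for neighbours in a $4$-pencil, and $0$ for all other joined pairs;
\item every closed walk of length three has weight in $\ZZ_{\geq0}$.
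\end{itemize}

A $4$-pencil is \emph{forced} if it lies in an irreducible localization of rank three other than $\Ac(B_3)$. In $B_3$ and $C_3$, every walk from a short root to a long root has positive weight. Hence:
\begin{equation}\label{force}
\parbox{0.84\textwidth}{If $x,z$ are joined and $w(x,y,z)<w(x,z)$, then they are neighbours in a $4$-pencil, $w(x,y,z,x)=0$, and the pencil is forced by a model in which $x$ is short.}
\end{equation}

\subsection{The models}
The following data are read off from the definitions. In $\Phi_{11}$ the $4$-pencils are the three sets $\{e_i,e_j,e_i\pm e_j\}$ and $\{e_1+e_2,e_3,v^\pm\}$. The $3$-pencils are the four of $B_3$ and the four sets $\{e_i,\,e_j+\varepsilon e_3,\,v^\varepsilon\}$ with $\{i,j\}=\{1,2\}$. The remaining pairs are
\[
e_3\perp e_1-e_2,\qquad v^\varepsilon\perp e_1-e_2,\qquad v^\varepsilon\perp e_i-\varepsilon e_3\quad(i=1,2).
\]
The data for $\Phi_{10}$, $\Phi'_{10}$ and $B_3$ follow by deletion. In $\Phi_6,\Phi_7,\Phi_8,C_3$ we have $2e_i\perp e_j\pm e_k$, and $e_i+e_j\perp e_i-e_j$ if $2e_i$ and $2e_j$ are both absent; all other pairs are joined.

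\begin{lemma}\label{facts}
In a model the following statements hold.
\begin{enumerate}
\item Let a root lie in two $4$-pencils. Then it is long in both and the model is $C_3$; or it is some $e_i$ and short in both; or it is $e_1+e_2$ in $\Phi_{11}$, long in one and short in the other.
\item A neighbour $t$ of $z$ is equal or joined to one of the two neighbours of $z$ in any given pencil containing $z$.
\item Let $\{c,b,b'\}$ be a $3$-pencil and let any pencil containing $c$ be given. After possibly exchanging $b$ and $b'$, that pencil contains a neighbour $d$ of $c$ which is joined to $b$ and satisfies $w(b,d)\leq w(b,c,d)$.
\item Let $\{y,y',y''\}$ be a $3$-pencil. Suppose that $d$ is a neighbour of $y$ and of $y'$ in $4$-pencils, that $w(d,y)=w(d,y')$, and that $d$ is joined to $y''$. Then $w(d,y'')=w(d,y)-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate from the lists. For (2), go through the pairs $y,y'\perp t$. If they are the two neighbours of $z$ in a pencil, then $z\perp t$ or $z$ is opposite to $t$.

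Part (3) is clear if the two pencils coincide. Otherwise, by (2), each of $b,b'$ is joined to a neighbour of $c$ in the given pencil. If both inequalities fail, then by \eqref{force} both $b$ and $b'$ are short in some $4$-pencil, and the model is neither $B_3$ nor $C_3$. The only $3$-pencil with two such roots is $\{e_1,e_2,e_1+e_2\}$ in $\Phi'_{10}$. There the root $d$ joined to $b$ is $b\pm e_3$. It lies in a $3$-pencil with $b'$, so $w(b',d)=0$.

In (4), the model $C_3$ would give $d\perp y''$. So (1) gives $d=e_i$ and $w(d,y)=1$. No $3$-pencil consists of three roots that are long in pencils through $e_i$. Hence $w(d,y'')=0$.
\end{proof}

For a $4$-pencil $\Ac_X$ in a model $\Ac_Y$, draw $S(X,Y)$ using the two short roots as unit vectors. Put
\[
Q=\{0,1\}^2,\qquad R=\{0,1\}\times\{-1,0,1\},\qquad D=\{(0,0),(\pm1,0),(0,\pm1)\}.
\]
Up to translations and symmetries of the square, the sets are as follows.
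\[
\begin{array}{ll|ll}
\Phi_8&Q&C_3&Q\cup\{(\frac12,\frac12)\}\\[2pt]
\Phi'_{10}&R&B_3&D\\[2pt]
\Phi_{10}&D\cup\{(1,1)\}&\Phi_{11}&R\cup\{(\frac12,0)\},\ \ D\cup\{(1,1),(1,-1)\},\ \ D\cup\{\pm(1,1)\}
\end{array}
\]
The integer points are roots, and the other points are halves of roots.

A \emph{string} parallel to $c\in\Ac_X$ is the set of points on a line parallel to $\alpha_c$, provided there are at least two. Together with $c$ it forms a pencil, in which its ends are the neighbours of $c$. For an integer point $y$ of the string, $2^{-w(y,c)}$ and $2^{w(c,y)}$ are the distances from $y$ to the nearest and to the farthest other point, in units of $\alpha_c$. The next lemma is read off from the table.

\begin{lemma}\label{strings}
In \textup{(1)} and \textup{(2)}, assume that the model is neither $B_3$ nor $C_3$.
\begin{enumerate}
\item For each long $c$ there is a two-point string parallel to $c$, each point $y$ of which satisfies $w(a,y)=0$ for some short $a$.
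\item Call $y$ \emph{good} if it is a neighbour of a long $c$ with $w(y,c)=0$. Parallel to each short $a$ there is a two-point string with both points good, or a string of length two with a good middle point. The former occurs for at least one $a$.
\item If $y$ lies on a two-point string parallel to one short root, then $y$ is joined to the other short root $a'$, and $w(y,a')=0$.
\item Let $y$ lie on a two-point string parallel to $e$, let $f,f'\in\Ac_X$ be the neighbours of $e$, and suppose that $y\perp f$. Then $w(y,f')\leq w(y,e,f')$, and equality implies that $y,f'$ are neighbours in a $4$-pencil.
\end{enumerate}
\end{lemma}

Call a walk \emph{exceptional} if it is $(e_3,\,e_1+e_2,\,e_1-e_2)$ in a model $\Phi_{10}$ or $\Phi_{11}$. Its weight in that model is $0$, and its second step joins opposite hyperplanes.

\begin{lemma}\label{slide}
Let $(x,y,z)$ be a walk with $x\perp z$. There is a pencil containing $z$ in which the two neighbours $y_1,y_2$ of $z$ are also neighbours of $x$, such that
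\[
w(x,y_1,z)=w(x,y_2,z)\equiv w(x,y,z)\pmod\ZZ .
\]
Unless the walk is exceptional, we also have $w(x,y_i,z)\leq w(x,y,z)$.
\end{lemma}
\begin{proof}
Work in a model of $\Ac_{x\cap y\cap z}$ other than $C_3$. The polygon $P(x\cap z,\,x\cap y\cap z)$ is a parallelogram. Its vertices are neighbours of both $x$ and $z$, and $w(x,\cdot)$ takes the same value on all four. By Lemma~\ref{facts}(1), $z$ is long in at most one $4$-pencil. So one of the sides parallel to $z$ has ends $y_1,y_2$ with $w(y_i,z)=0$.

The inequality can fail only if $w(x,y_i)=1$ and $w(x,y,z)=0$. Then $x$ is short in two $4$-pencils, so $x=e_k$ and $z=e_i\pm e_j$. The lists show that a walk of weight $0$ between these is exceptional.
\end{proof}

\subsection{Forced pencils}

\begin{propo}\label{agree}
All models other than $B_3$ and $C_3$ which contain a given $4$-pencil have the same short members in it.
\end{propo}
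\begin{proof}
Suppose that two such models disagree. Let $S_1,S_2$ be their planar sets. In the first model, Lemma~\ref{strings}(1) gives a closed walk $(a,y,c,a)$ of weight $0$ with $a$ short and $c$ long. This is impossible in the second model. So the two localizations are different, and they meet only in the pencil.

Use the forms of the first model, and write those of the pencil as $e_1,e_2,e_1\pm e_2$. On $S_2$ use the forms of the second model, scaled so that its short roots are $e_1\pm e_2$. Its long roots are then $2e_1,2e_2$. So for $d\in S_2$ the weight $w(d,e_i)$ is one less than in the second model.

\emph{Case 1: $S_1=Q$, or $S_2$ is $R$ or $R\cup\{(\frac12,0)\}$.} Choose a string of $S_2$ of length one, parallel to some $c=e_1\pm e_2$, such that each of its ends $d$ satisfies $w(d,e_i)=-1$ for some $i$. This is possible by Lemma~\ref{strings}(2). If $S_2$ is one of the two sets named, take the string with ends $(0,0)$ and $(1,0)$; then $w(d,e_i)=-1$ for both $i$.

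Choose a two-point string of $S_1$ parallel to $c$ as in Lemma~\ref{strings}(1). Each of its points $b$ satisfies $w(e_i,b)=0$ for some $i$, and for both $i$ if $S_1=Q$. By Lemma~\ref{facts}(3) we can choose $b$ and $d$ with $w(b,d)\leq w(b,c,d)=0$. For a suitable $i$ the closed walk $(e_i,b,d,e_i)$ has negative weight, which is impossible.

\emph{Case 2.} Exchanging the two models if necessary, we are left with the case that both $S_1$ and $S_2$ consist of $D$ and one or two points $(\pm1,\pm1)$. We may assume that the first model contains $B_3\cup\{v^+\}$. In particular $w(e_2,e_1+e_3)=w(e_1,e_2+e_3)=0$.

In $S_2$, choose a vertex $d$ of $D$ on a two-point string parallel to a short root $c=e_1\pm e_2$. Then $d$ forms $3$-pencils with $e_1$ and with $e_2$, it is a neighbour of both $e_1\pm e_2$, and
\[
w(d,e_1)=w(d,e_2)=-1,\qquad w(d,e_1\pm e_2)=0,\qquad w(c,d)=0 .
\]
If $d$ is joined to $f=e_i\pm e_3$, the closed walk $(d,f,c,d)$ gives $w(d,f)\geq0$. If moreover $f=e_1+e_3$, the closed walk $(d,e_2,f,d)$ gives $w(f,d)\geq1$. In that case $d$ and $f$ are neighbours in a $4$-pencil, and $w(d,f)=0$. The same holds for $f=e_2+e_3$.

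Apply Lemma~\ref{facts}(2) and (4) to the pencil $\{e_1-e_2,\,e_1+e_3,\,e_2+e_3\}$. They show that $d$ is joined to exactly one of the last two members. By symmetry, let $d$ be joined to $e_1+e_3$ and $d\perp e_2+e_3$.

Put $f'=e_2-e_3$. Then $w(d,e_2,f')=0\leq w(d,f')$. By Lemma~\ref{strings}(4), $d$ and $f'$ are neighbours in a $4$-pencil and $w(d,f')=0$. Now Lemma~\ref{facts}(4), applied to $\{e_1+e_3,\,e_2-e_3,\,e_1+e_2\}$, gives $w(d,e_1+e_2)=-1$. This is a contradiction.
\end{proof}

From now on, ``short'' and ``long'' in a forced pencil refer to these models.

\begin{lemma}\label{square}
If $z$ is a neighbour of both $y$ and $t$, then every closed walk $(x,y,z,t,x)$ has nonnegative weight.
\end{lemma}
\begin{proof}
If $x\perp z$, then $(x,y,z)$ is not exceptional. By Lemmas~\ref{slide} and \ref{facts}(2), we can replace $y$ by a hyperplane equal or joined to $t$ without increasing the weight. So we may assume that one of the pairs $\{x,z\}$, $\{y,t\}$ is equal or joined.

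If the pair is equal, the walk splits into two closed walks of length two, and we are done. If it is joined, we get two closed walks of length three, whose total weight exceeds the given one by at most $1$. If the given weight is negative, both have weight $0$, and the pair consists of neighbours in a $4$-pencil. By \eqref{force} this pencil is forced in two different ways, contrary to Proposition~\ref{agree}.
\end{proof}

\begin{lemma}\label{turn}
Let $h$ be long in one forced pencil and short in another. Let $f'$ and $f$ be neighbours of $h$ in the first and the second pencil. Then $f'$ and $f$ are joined, and $w(h,f',f,h)=0$.
\end{lemma}
\begin{proof}
Consider the localization of rank three containing both pencils. Suppose first that it is not $\Ac(B_3)$. By Proposition~\ref{agree} and Lemma~\ref{facts}(1), it has the model $\Phi_{11}$ with $h=e_1+e_2$, $f'\in\{e_1,e_2\}$ and $f\in\{v^+,v^-\}$. The claim follows.

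We show that it cannot be $\Ac(B_3)$. Suppose it is. For every choice of $f$ and $f'$, these two lie in a $3$-pencil, and the model $B_3$ gives
\begin{equation}\label{minus}
w(f,f')=w(f,h,f')-1.
\end{equation}
Apply Lemma~\ref{strings}(1) to a model forcing the first pencil. We get a $3$-pencil $\{h,b,b'\}$ such that $w(f',b,h,f')=0$ for a suitable $f'$, and likewise for $b'$.

Apply Lemma~\ref{strings}(2) to a model forcing the second pencil. We get a string parallel to $h$. For each of its two points $d$, respectively for its middle point $d$, there is a neighbour $f$ of $d$ with $w(h,d,f,h)=0$.

We claim that $b$ and $d$ can be chosen with $w(b,d)\leq w(b,h,d)$. For a two-point string this is Lemma~\ref{facts}(3). A string of length two gives a forced $4$-pencil in which $h$ and $d$ are short. By Proposition~\ref{agree}, the localization spanned by this pencil and $b$ has a model in which they are short. Then Lemma~\ref{strings}(3) gives the claim.

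Using \eqref{minus}, we obtain
\[
w(b,d,f,f',b)\leq w(h,d,f,h)+w(f',b,h,f')-1=-1 .
\]
Since $f$ is a neighbour of both $d$ and $f'$, this contradicts Lemma~\ref{square}.
\end{proof}

\subsection{Closed walks}

\begin{propo}\label{walks}
The weight of every closed walk is a nonnegative integer.
\end{propo}
\begin{proof}
Take a shortest closed walk of non-integral weight. It has length at least four, and $x\perp z$ for any three consecutive terms $x,y,z$. Let $x,y,z,t$ be consecutive. By Lemma~\ref{slide} we may replace $z$ by a neighbour of $t$, keeping the weight modulo $\ZZ$. By the same lemma and Lemma~\ref{facts}(2), we may then replace $y$ by a hyperplane equal or joined to $t$. This contradicts minimality. So all closed walks have integral weight.

Now suppose that there are closed walks of negative weight. Call one \emph{minimal} if it has the least length $r$ and, subject to this, the fewest steps between opposite hyperplanes. Then $r\geq4$.

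Let $(a_i)_{i\in\ZZ/r}$ be minimal. Say that position $i$ is \emph{rising} if $a_{i-1}$ and $a_{i+1}$ are joined, or if $(a_{i-1},a_i,a_{i+1})$ is exceptional. In the first case, minimality and \eqref{force} show that $a_{i-1}$ is short and $a_{i+1}$ is long in a forced pencil, and that $w(a_{i-1},a_i,a_{i+1},a_{i-1})=0$.

If $i$ is not rising, then $a_{i-1}\perp a_{i+1}$. By Lemma~\ref{slide} and minimality, $a_i$ is then a neighbour of both $a_{i-1}$ and $a_{i+1}$. Together with Lemma~\ref{facts}(2), this gives:
\begin{equation}\label{move}
\parbox{0.84\textwidth}{If neither $i$ nor $i+1$ is rising, then changing only $a_i$ gives a minimal walk in which $i+1$ is rising.}
\end{equation}

\emph{Positions $j-2$ and $j$ are never both rising.} Suppose they are, and write the five terms involved as $x,y,h,y',z$.

There is a forced pencil in which $h$ is long, with a short member $f'$ such that $w(x,f')=w(x,y,h,f')$. If $x$ and $h$ are joined, take $f'=x$, with the convention $w(x,x)=0$. If $(x,y,h)$ is exceptional, take $f'=e_1$.

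Likewise there is a forced pencil in which $h$ is short, with a long member $f$ such that $w(f,z)=w(f,h,y',z)$. Take $f=z$ if $h$ and $z$ are joined, and $f=e_1+e_3$ if $(h,y',z)$ is exceptional.

By Lemma~\ref{turn},
\[
w(x,f',f,z)=w(x,y,h)+w(h,f',f,h)+w(h,y',z)=w(x,y,h,y',z).
\]
This replaces four steps by at most three, contrary to minimality.

If $r=4$, Lemma~\ref{square} shows that every position is rising, which we have just excluded. So $r\geq5$. In any minimal walk in which $j$ is rising, $j-3$ is rising too. Otherwise \eqref{move} would make $j-2$ rising without affecting position $j$.

By \eqref{move}, some minimal walk has a rising position $j$. Then $j-3$ is rising, so neither $j-2$ nor $j-1$ is. Change $a_{j-2}$ to make $j-1$ rising. Position $j$ is still rising, hence so is $j-3$. Now $j-3$ and $j-1$ are both rising, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{glue}]
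Since $\Ac$ is irreducible, any two hyperplanes are connected by a walk. Fix $a_0\in\Ac$. By Proposition~\ref{walks}, the walks from $a_0$ to $a$ have a least weight $\varphi(a)$, and
\[
w(a,b)+\varphi(a)-\varphi(b)\in\ZZ_{\geq0}
\]
for all joined $a,b$. Hence the forms $2^{-\varphi(a)}\alpha_a$ are standard on every pencil.

With these forms, let $\alpha_1,\dots,\alpha_\ell$ be the inward forms of the walls of a chamber. For the chamber across the $i$-th wall they are $-\alpha_i$ and $\alpha_j+c_j\alpha_i$ for $j\neq i$. Here $c_j\in\{0,1,2\}$, because each localization of rank two carries a root system of type $A_1^2$, $A_2$ or $B_2$. So the walls of all chambers generate the same lattice. Every hyperplane is a wall of some chamber, and therefore $\Ac$ is crystallographic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorems~\ref{small} and \ref{glue}, the arrangement is crystallographic. By Theorem~\ref{CHthm} it is a restriction of a Weyl arrangement. The restrictions of the classical Weyl arrangements are the $\Ac(A_\ell)$ and the $\Ac_\ell^k$. The restrictions of dimension at least five of the exceptional ones are the thirteen listed, see \cite[Ch.~6 and App.~C]{OT}.
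\end{proof}

\end{document}
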